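\documentclass[a4paper,11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{definition}{Definition}[section]

\newcommand{\myparagraph}[1]{\smallskip\noindent{\textbf{\sffamily #1} \ }}
\newcommand{\defparproblem}[4]{\medskip\noindent\fbox{\begin{minipage}{0.96\textwidth}
#1\hfill{\bf Parameter:} #3\\ {\bf Input:} #2\\ {\bf Question:} #4\end{minipage}}\medskip}
\newcommand{\bigoh}{\mathcal{O}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\vmc}{\textsc{Vertex Multicut}}
\newcommand{\emc}{\textsc{Edge Multicut}}
\newcommand{\chd}{\textsc{Coupled Horn Deletion}}
\newcommand{\No}{\textsc{No}}
\newcommand{\vin}{\math{}}
\renewcommand{\vin}{\mathsf{in}}
\newcommand{\vout}{\mathsf{out}}
\newcommand{\dist}{\mathrm{dist}}

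\title{\bf Multicut in Linear Parameterized Time\\ via Skew-Symmetric Cuts}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In \vmc{} we are given a graph with $n$ vertices and $m$ edges, $p$ pairs of vertices and an integer $k$, and we must separate every pair by deleting at most $k$ vertices. The problem has been known to be fixed-parameter tractable since 2011, but no algorithm with a linear dependence on the input size was known, even for the edge version. We give one.

Our main tool is a $k^{\bigoh(k)}|\Phi|$ time algorithm for a clause deletion problem, \chd{}, in which certain pairs of clauses of a formula $\Phi$ can be deleted for the price of one. It branches on minimum cuts in a skew-symmetric graph, following Ramanujan and Saurabh. When the cut is too expensive, it merges two flow paths that the solution must cut at a common pair. We obtain the following deterministic algorithms.
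\begin{itemize}
\item \vmc{} and \emc{} can be solved in time $k^{\bigoh(k)}(n+m+p)$. The best previous bounds were $k^{\bigoh(k)}n^{\bigoh(1)}$ and, for the edge version, $f(k)(n+m+p)^{1+o(1)}$. Our algorithm uses neither shadow removal nor flow-augmentation.
\item \textsc{Fuzzy Cluster Editing} and \textsc{Coupled MinCut} can be solved in time $k^{\bigoh(k)}$ times the input size.
\end{itemize}
\end{abstract}

\section{Introduction}

Let $G=(V,E)$ be an undirected graph and let $\T$ be a family of pairs of vertices, called \emph{requests}. A \emph{multicut} is a set $X\subseteq V$ that meets every path joining the two ends of a request. A problem with parameter $k$ is \emph{fixed-parameter tractable} (FPT) if it can be solved in time $f(k)$ times a polynomial in the input size. We are interested in making this polynomial linear for the following problem.

\defparproblem{\vmc}{A graph $G$ with $n$ vertices and $m$ edges, a family $\T$ of $p$ requests, an integer $k$.}{$k$}{Is there a multicut of size at most $k$?}

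\noindent
In \emc{} one deletes edges instead. Our main result is the following.

\begin{theorem}\label{thm:main}
There is a deterministic algorithm that, given an instance of \vmc{} or \emc{}, runs in time $k^{\bigoh(k)}(n+m+p)$ and returns a multicut of size at most $k$, or reports correctly that there is none.
\end{theorem}

We derive it from an algorithm for a problem on formulas. A \emph{coupled Horn formula} consists of
\begin{itemize}
\item \emph{hard} clauses, each of the form $x\to y$ or $\bar x\vee\bar y$, where $x,y$ are variables;
\item \emph{soft} clauses of the form $x\to y$ with $x\ne y$, partitioned into \emph{bundles} of size one or two.
\end{itemize}
For every bundle $\{x\to y,\ x'\to y'\}$ of size two, the hard clauses must include the \emph{coupling clauses} $\bar y\vee\bar x'$ and $\bar y'\vee\bar x$.

\defparproblem{\chd}{A coupled Horn formula $\Phi$, a set $L$ of literals, an integer $k$.}{$k$}{Is there an assignment that makes $L$ true, satisfies all hard clauses, and violates clauses of at most $k$ bundles?}

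\begin{theorem}\label{thm:chd}
There is a deterministic algorithm that, given an instance of \chd{}, runs in time $k^{\bigoh(k)}|\Phi|$ and returns such an assignment, or reports correctly that there is none.
\end{theorem}

\myparagraph{Overview of our algorithm.}
The implication graph of a 2-CNF formula is skew-symmetric. Ramanujan and Saurabh~\cite{RS13} observed that in such a graph the conjugate of a minimum cut is again a minimum cut. They turned this into a linear time branching algorithm for \textsc{Almost 2-SAT}, whose measure is the gap between the budget and the minimum cut. We apply their method to $\Phi$ while ignoring the bundles. It yields an assignment that violates $t$ soft clauses, together with $t$ paths on each of which the unknown solution violates a clause. If $t\le k$, we are done. Otherwise we use the following rule.

\begin{quote}
If there are more than $k$ paths, then the solution pays for two of them with a single bundle. Guess these two paths, and replace the candidates for that bundle by a gadget of hard clauses that selects one candidate free of charge.
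\end{quote}

The coupling clauses make such a gadget possible. No bundle can precede the true one on both paths, so the undominated candidates appear on the two paths in opposite orders, and a choice among them is expressible in 2-CNF. The solution may violate a path many times, but we only use its first violation in a suitable ordering of the clauses. The rule lowers the budget by one and destroys only two paths, so the same measure bounds the whole search.

To apply this to \vmc{}, suppose that a multicut $W$ of size $k+1$ is known. For each component of the solution that meets $W$, we write reachability in that component as a Horn formula. A preliminary branching ensures that each vertex takes part in at most two of these formulas, and its two copies form a bundle. Finally, we obtain $W$ without losing a factor of $n$ by making one recursive call on an instance that is smaller by a $1/k^{\bigoh(1)}$ fraction.

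\myparagraph{Applications.}
\emph{Multicut.} Marx~\cite{Marx06} asked whether the problem is FPT. This was settled by Marx and Razgon~\cite{MR14}, with running time $2^{\bigoh(k^3)}n^{\bigoh(1)}$, and independently by Bousquet, Daligault and Thomass\'e~\cite{BDT18}. Later work has followed two directions. For the dependence on $k$, the best bound is $k^{\bigoh(k)}n^{\bigoh(1)}$, due to Chu et al.~\cite{Chu26}. For the dependence on the input size, Lokshtanov, Ramanujan and Saurabh~\cite{LRS18} removed the cost of iterative compression from the algorithm of~\cite{MR14}, which left a bound that is still at least quadratic. Recently Anand, Lee, Long and Saranurak~\cite{ALLS26} reached almost linear time for \emc{} by speeding up shadow removal. To our knowledge, linear time was open for both versions. Theorem~\ref{thm:main} achieves it while matching the dependence on $k$ of~\cite{Chu26}.

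\emph{Clustering and coupled cuts.} \textsc{Fuzzy Cluster Editing} reduces to \emc{}~\cite{DEFI06}. \textsc{Coupled MinCut} was shown to be FPT by means of flow-augmentation~\cite{KKPW21}. We solve both in linear FPT time.

\myparagraph{Related results and techniques.}
Lemma~\ref{lem:cut} is the method of~\cite{RS13}, in the residual graph form found independently by Iwata, Oka and Yoshida~\cite{IOY14}. Filtering two flow paths so that their coupled edges appear in opposite orders is an idea of Kim, Kratsch, Pilipczuk and Wahlstr\"om~\cite{KKPW21,KKPW23}. The encoding of multicuts with one layer per component is due to Kim et al.~\cite{KMPSW24}. These papers first use flow-augmentation to make the solution a minimum cut. Our merging rule and Lemma~\ref{lem:lists} remove the need for that step.

The reduction to two layers is a variant of the reduction to bipedal instances in~\cite{MR14,Chu26}. From~\cite{Chu26} we take the branching on forced vertices and the statement of Lemma~\ref{lem:regions}(b), which we prove by the rounding of~\cite{GVY04}; see also~\cite{CPPW13}. The recursion by shrinking follows Bodlaender~\cite{Bod96} and Korhonen~\cite{Kor25}, and the partition of a spanning tree in Lemma~\ref{lem:requests} is in the spirit of Feige and Mahdian~\cite{FM06}.

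\myparagraph{Organization of the paper.}
Section~\ref{sec:prelim} fixes notation. Section~\ref{sec:structure} contains the structural results on cuts, lists and fronts. Section~\ref{sec:algo} proves Theorem~\ref{thm:chd}. Section~\ref{sec:apps} proves Theorem~\ref{thm:main} and the other applications.

\section{Preliminaries}\label{sec:prelim}

We work in the word RAM model. For $k\le1$, the bounds $k^{\bigoh(k)}$ and $k^{\bigoh(1)}$ stand for constants.

\myparagraph{Graphs.}
Undirected graphs are simple. For $R\subseteq V$, the set $N(R)$ consists of the vertices outside $R$ that have a neighbor in $R$, and $N[R]=R\cup N(R)$. The function $R\mapsto|N(R)|$ is submodular. A multicut may contain ends of requests. The two ends of a request may coincide, in which case every multicut contains that vertex. Deleting a vertex also deletes the requests that contain it. We use two known algorithms.

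\begin{proposition}[Nagamochi and Ibaraki~\cite{NI92}]\label{prop:ni}
Given a graph $H$ and an integer $K\ge1$, one can find in linear time a spanning subgraph $H_1$ with at most $K|V(H)|$ edges such that the ends of every edge in $E(H)\setminus E(H_1)$ are joined in $H_1$ by $K$ internally vertex-disjoint paths.
\end{proposition}

\begin{proposition}[Iwata, Yamaguchi and Yoshida~\cite{IYY18}]\label{prop:iyy}
Let some vertices of a graph carry labels. Consider the functions $h\colon V\to\{0,1,2\}$ that give total weight at least $2$ to the vertices of every path whose ends carry different labels. Given $K\ge1$, one can in time $\bigoh(K(n+m))$ find such a function minimizing $\sum_v h(v)$, or conclude that the minimum exceeds $K$.
\end{proposition}

This is the main theorem of~\cite{IYY18} for equality constraints, with values doubled.

\myparagraph{Formulas and skew-symmetric graphs.}
The \emph{implication graph} of a 2-CNF formula has the literals as vertices. A clause $\ell\to\ell'$ gives the two \emph{conjugate} arcs $(\ell,\ell')$ and $(\bar\ell',\bar\ell)$. Taking conjugates turns a path $P$ from $\ell$ to $\ell'$ into a path $\bar P$ from $\bar\ell'$ to $\bar\ell$. We write $\bar L=\{\bar\ell:\ell\in L\}$. In linear time one can either satisfy a 2-CNF formula or find a literal $\ell$ that lies in the same strongly connected component as $\bar\ell$~\cite{APT79}.

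Arcs of soft clauses have capacity $1$, and arcs of hard clauses have infinite capacity. An \emph{$L$-cut} is a set $Y$ of literals with $L\subseteq Y$ and $Y\cap\bar L=\emptyset$. Its capacity is the total capacity of the arcs leaving it. Let $\lambda(L)$ be the minimum capacity of an $L$-cut, or $\infty$ if there is no $L$-cut. This is the maximum value of a flow from $L$ to $\bar L$.

\myparagraph{Selectors.}
Our algorithm adds gadgets to the formula, so we work with slightly more general instances. Call the variables of the input formula \emph{ordinary}. A \emph{selector} is a sequence $z_1,\dots,z_s$ of new variables with hard clauses $z_{a+1}\to z_a$ for $1\le a<s$. Every other clause that contains one of these variables is hard and has the form $\ell\to y$, where $\ell$ is a literal of the selector and $y$ is an ordinary variable. The two \emph{ladders} of the selector are the sequences $(z_1,\dots,z_s)$ and $(\bar z_s,\dots,\bar z_1)$. If an assignment satisfies the hard clauses, then the true literals of each ladder form a prefix of it.

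An \emph{instance} $(\Phi,L,k)$ may contain selectors, and $L$ may contain their literals. An assignment is \emph{feasible} if it makes $L$ true and satisfies the hard clauses. It is a \emph{solution} if, in addition, it violates clauses of at most $k$ bundles.

\section{Skew-symmetric cuts, lists and fronts}\label{sec:structure}

\subsection{Minimum cuts}

If a feasible assignment violates $t$ soft clauses, then its true literals form an $L$-cut of capacity $2t$. Hence an instance with a solution has $\lambda(L)\le4k$.

\begin{lemma}\label{lem:cut}
In time $\bigoh((k+1)|\Phi|)$ one can conclude that $\lambda(L)>4k$, or find one of the following.
\begin{enumerate}
\item[(a)] A literal $\ell$ such that $\lambda(L\cup\{\ell\})>\lambda(L)$ and $\lambda(L\cup\{\bar\ell\})>\lambda(L)$.
\item[(b)] A feasible assignment that violates exactly $t=\lambda(L)/2$ soft clauses, together with $t$ paths from $L$ to $\bar L$ that between them use each soft clause at most once.
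\end{enumerate}
\end{lemma}

\begin{proof}
Run at most $4k+1$ augmentations of the Ford--Fulkerson algorithm. We may assume that this gives a maximum flow of value at most $4k$. An $L$-cut is minimum if and only if no residual arc leaves it. Let $D$ consist of the residual arcs, their conjugates, and the arcs $(\bar\ell,\ell)$ for $\ell\in L$. Then $D$ is the implication graph of a 2-CNF formula.

We claim that no arc of $D$ leaves a minimum $L$-cut $Y$. Put $Y^*=\{\ell:\bar\ell\notin Y\}$. This is an $L$-cut, and an arc leaves $Y$ exactly when its conjugate leaves $Y^*$. So $Y^*$ is minimum as well. No residual arc leaves $Y^*$, and therefore no conjugate of a residual arc leaves $Y$. The remaining arcs of $D$ end in $L\subseteq Y$. This proves the claim.

If some $\ell$ and $\bar\ell$ lie in one strongly connected component of $D$, then no minimum $L$-cut contains exactly one of them, and we have outcome (a). Otherwise we obtain an assignment $\psi$ whose set $Z$ of true literals is closed in $D$. Thus $Z$ is a minimum $L$-cut, and $\psi$ is feasible. The arcs leaving $Z$ are the two arcs of each soft clause violated by $\psi$, so there are $t=\lambda(L)/2$ such clauses.

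Decompose the flow into $2t$ paths, discarding cycles. Each path leaves $Z$ exactly once and does not return. For an arc $e$ leaving $Z$, let $Q_e$ be the part of its flow path from $L$ to the tail of $e$. For a violated clause with arcs $e$ and $\bar e$, concatenate $Q_e$, the arc $e$, and the conjugate of $Q_{\bar e}$. The result is a path from $L$ to $\bar L$. The paths $Q_e$ lie inside $Z$ and share no soft arc, and no clause has both of its arcs inside $Z$. Hence these $t$ paths use each soft clause at most once.
\end{proof}

\subsection{The lists of a path}

Let $Q$ be a path from $L$ to $\bar L$. A \emph{run} of $Q$ is a maximal subpath whose vertices are all positive ordinary literals. No arc goes from a negative ordinary literal to a positive ordinary literal. So a run either starts at the first vertex of $Q$, or is immediately preceded by a literal of a selector, which we call its \emph{trigger}.

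\begin{definition}
The \emph{initial list} of $Q$ consists of the soft clauses on the run that starts at the first vertex of $Q$, in their order along $Q$. It is empty if there is no such run. For a ladder $\alpha$, the \emph{$\alpha$-list} of $Q$ consists of the soft clauses on all runs with a trigger in $\alpha$. They are ordered by the position of the trigger in $\alpha$, and then along the run. The \emph{lists belonging to} a path $P$ are the initial lists and the $\alpha$-lists of $P$ and of $\bar P$.
\end{definition}

With $j$ selectors, at most $4j+2$ lists belong to $P$. Each can be computed in linear time.

\begin{definition}
An assignment \emph{stops} a list at a clause $c$ if it violates $c$ and makes both variables of every earlier clause of the list true.
\end{definition}

\begin{lemma}\label{lem:lists}
Let $\varphi$ be a feasible assignment and let $P$ be a path from $L$ to $\bar L$. Then $\varphi$ stops some list belonging to $P$.
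\end{lemma}

\begin{proof}
Mark the two ends of $P$ and all selector literals on $P$. The first mark is true and the last is false, so some true mark $\ell$ is followed by a false mark $\ell'$. The ordinary literals on the subpath from $\ell$ to $\ell'$ form a block of positive literals followed by a block of negative literals; either block may be empty. Some arc of this subpath goes from a true literal to a false literal. It belongs to a violated soft clause $c$, so it lies within one of the two blocks.

If it lies in the positive block, then $c$ is on a run of $P$ that is initial or has the true trigger $\ell$. If it lies in the negative block, then $c$ is on a run of $\bar P$ that is initial or has the true trigger $\bar\ell'$. Let $\Lambda$ be the list to which this run contributes, and let $c_0$ be the first violated clause of $\Lambda$.

The true literals of a ladder form a prefix. Hence the run containing $c_0$ and all earlier runs of $\Lambda$ are initial or have true triggers, and so they start at true literals. Along a run, all literals remain true until a violated clause is reached. Therefore $\varphi$ stops $\Lambda$ at $c_0$.
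\end{proof}

\subsection{Fronts}

Let $\Lambda$ and $\Lambda'$ be lists with no common clause. A bundle is \emph{shared} if it has one clause in $\Lambda$ and one in $\Lambda'$. One shared bundle \emph{dominates} another if it comes earlier in both lists. The \emph{front} of $(\Lambda,\Lambda')$ is the sequence $\beta_1,\dots,\beta_s$ of undominated shared bundles, in the order of $\Lambda$. In $\Lambda'$ they appear in the opposite order. The front can be computed in linear time by a scan of $\Lambda$. Write
\[
\beta_a=\{x_a\to y_a,\ x'_a\to y'_a\},
\]
where the first clause is in $\Lambda$ and the second is in $\Lambda'$.

\begin{definition}
Suppose that $s\ge1$. To \emph{merge} $\Lambda$ and $\Lambda'$, delete the soft clauses of $\beta_1,\dots,\beta_s$, decrease $k$ by one, and add a selector $z_1,\dots,z_{s-1}$ with the hard clauses
\[
z_a\to y_a\quad\text{and}\quad \bar z_a\to y'_{a+1}\qquad(1\le a<s).
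\]
All existing hard clauses are kept. If $s=1$, no selector is added.
\end{definition}

\begin{lemma}\label{lem:merge}
\begin{enumerate}
\item[(a)] Every solution of the merged instance restricts to a solution of the original instance.
\item[(b)] If a solution $\varphi$ stops $\Lambda$ and $\Lambda'$ at the two clauses of one bundle, then the front is nonempty and the merged instance has a solution.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Let $r$ be the least index with $z_r$ false, or $r=s$ if there is none. For $a<r$, the variable $y_a$ is true. By a coupling clause $x'_a$ is false, so both clauses of $\beta_a$ hold. For $a>r$, the variable $z_{a-1}$ is false, so $y'_a$ is true and $x_a$ is false. Again both clauses hold. Thus $\beta_r$ is the only deleted bundle that can be violated.

(b) Let $\beta$ be the bundle in question. If a shared bundle $\{x\to y,\ x'\to y'\}$ dominated $\beta$, then $\varphi$ would make all four of its variables true, contrary to the coupling clauses. So $\beta=\beta_r$ for some $r$. For $a<r$, the bundle $\beta_a$ precedes $\beta$ in $\Lambda$, so $y_a$ is true. For $a>r$, it precedes $\beta$ in $\Lambda'$, so $y'_a$ is true. Extend $\varphi$ by making $z_a$ true exactly when $a<r$. All new clauses hold, and the violated bundle $\beta_r$ has been deleted.
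\end{proof}

\section{Algorithm for \chd}\label{sec:algo}

We now prove Theorem~\ref{thm:chd}.

\medskip\noindent{\bf Description of Algorithm.}
On an instance $(\Phi,L,k)$, return \No{} if $k<0$. Otherwise apply Lemma~\ref{lem:cut}.
\begin{enumerate}
\item If $\lambda(L)>4k$, return \No.
\item In outcome (a), recurse on $(\Phi,L\cup\{\ell\},k)$ and on $(\Phi,L\cup\{\bar\ell\},k)$.
\item In outcome (b) with $t\le k$, return the assignment.
\item In outcome (b) with $t>k$, consider every pair of lists that belong to two different paths among the $t$ paths and have a nonempty front. For each such pair, merge the lists and recurse.
\end{enumerate}
In steps 2 and 4 we return a solution if some recursive call finds one, and \No{} otherwise.

\medskip\noindent{\bf Correctness.}
Every returned assignment is a solution, by Lemma~\ref{lem:cut} and Lemma~\ref{lem:merge}(a). Conversely, suppose that the instance has a solution $\varphi$. Then step 1 does not apply, and in step 2 the assignment $\varphi$ is a solution in one of the branches.

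Consider step 4. By Lemma~\ref{lem:lists}, for each of the $t$ paths, $\varphi$ stops a list belonging to it. The paths share no soft clause, so the $t$ stopping clauses are distinct. They lie in at most $k<t$ bundles, and hence two of them form a bundle. By Lemma~\ref{lem:merge}(b), the branch that merges the corresponding lists has a solution. Correctness follows by induction on the depth of the recursion, which we bound next.

\medskip\noindent{\bf Running time.}
Define the measure $\mu=5k-\lambda(L)$. It is at most $5k$ at the root, and nonnegative at every call that passes step 1. Step 2 decreases it by at least one.

A merge in step 4 deletes only soft clauses that are used by the two chosen paths. The other $t-2$ paths survive. Together with their conjugates, they form $2(t-2)$ paths from $L$ to $\bar L$ with no soft arc in common. So $\lambda(L)$ drops by at most $4$, while $5k$ drops by $5$. Thus $\mu$ decreases here too, and the depth is at most $5k+1$.

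There are at most $k$ selectors at any time and $t\le2k$, where $k$ is the initial budget. Hence step 4 considers $\bigoh(k^2)$ lists and makes $\bigoh(k^4)$ calls. A merge adds a constant number of variables and clauses per deleted bundle, so the formula keeps size $\bigoh(|\Phi|)$. The search tree has $k^{\bigoh(k)}$ nodes, each processed in time $k^{\bigoh(1)}|\Phi|$. This proves Theorem~\ref{thm:chd}.\qed

\section{Applications}\label{sec:apps}

\subsection{Compressing a multicut}

A \emph{labeled instance} consists of an instance $(G,\T,k)$ of \vmc{}, disjoint nonempty \emph{classes} $W_1,\dots,W_q\subseteq V$ whose union is a multicut, and a set $U$ of undeletable vertices that contains all classes. For $X\subseteq V\setminus U$, let $C_i(X)$ be the set of vertices reachable from $W_i$ in $G-X$. We call $X$ \emph{separating} if $|X|\le k$, the sets $C_i(X)$ are pairwise disjoint, and none of them contains both ends of a request.

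A \emph{half-cut} is a function $h\colon V\to\{0,1,2\}$ that vanishes on $U$ and gives weight at least $2$ to every path between different classes. Let $\nu$ be the minimum total weight of a half-cut. If a separating set exists, then $\nu\le2k$. A vertex is \emph{forced} if every minimum half-cut is positive on it. Equivalently, adding it to $U$ increases $\nu$.

In time $k^{\bigoh(1)}(n+m)$ we can find a minimum half-cut or conclude that $\nu>2k$. To do so, replace each vertex of $U$ by $2k+1$ twins and apply Proposition~\ref{prop:iyy}. A function of weight at most $2k$ vanishes on one of these twins, and then a minimum one vanishes on all of them. Testing the at most $2k$ vertices in the support of a minimum half-cut finds all forced vertices within the same bound.

An \emph{$i$-region} is a set $R\supseteq W_i$ that avoids the other classes and satisfies $N(R)\cap U=\emptyset$. Assume that $\nu$ is finite, and let $\lambda_i$ be the minimum of $|N(R)|$ over all $i$-regions. Among the $i$-regions $R$ that attain this minimum and in which every vertex is reachable from $W_i$ within $G[R]$, let $Z_i$ be maximal. This is the usual furthest minimum cut, and it can be computed with $\bigoh(\lambda_i+1)$ linear time searches. We have
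\begin{equation}\label{eq:furthest}
|N(R)|>\lambda_i\quad\text{for every $i$-region $R$ that meets }N(Z_i).
\end{equation}
Indeed, otherwise $R\cup Z_i$ would attain the minimum by submodularity, and the part of it reachable from $W_i$ would contradict the maximality of $Z_i$.

\begin{lemma}\label{lem:regions}
Suppose that $\nu$ is finite.
\begin{enumerate}
\item[(a)] We have $\nu\le\sum_i\lambda_i$. If equality holds, then every vertex lies in at most two of the sets $Z_i$.
\item[(b)] If no vertex is forced, then $\nu=\sum_i\lambda_i$.
\end{enumerate}
\end{lemma}

\begin{proof}
Call a family $(R_1,\dots,R_q)$ \emph{compatible} if each $R_i$ is an $i$-region and $R_i\cap N[R_j]=\emptyset$ for $i\neq j$. Let its \emph{cost} at a vertex $v$ be $\min(2,|\{i:v\in N(R_i)\}|)$. A path from $W_i$ to $W_j$ meets both $N(R_i)$ and $N(R_j)$, so these costs form a half-cut. Thus a compatible family has total cost at least $\nu$.

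(a) Let $R_i=Z_i\setminus\bigcup_{j\ne i}N[Z_j]$. Let $a(v)$ count the indices $j$ with $v\in Z_j$, and let $b(v)$ count those with $v\in N(Z_j)$. If $v\in N(R_i)$, then $b(v)\ge1$ and $v\notin Z_j$ for all $j\neq i$. It follows that the family is compatible. It also follows that its cost at $v$ is $0$ if $b(v)=0$ or $a(v)\ge2$, and at most $1$ if $a(v)=1$. So the cost at $v$ is at most $b(v)$, and it is strictly less whenever
\begin{equation}\label{eq:bad}
b(v)\ge1\quad\text{and}\quad a(v)+b(v)\ge3.
\end{equation}
Summing over $v$ gives $\nu\le\sum_i\lambda_i$.

If equality holds, then no vertex satisfies \eqref{eq:bad}. Suppose that $a(v)\ge3$. Every neighbor $u$ of $v$ has $a(u)+b(u)\ge3$, hence $b(u)=0$ and $a(u)\ge3$. So $a\ge3$ on the whole component of $v$. But this component contains a vertex of some class, at which $a=1$. This is a contradiction.

(b) Let $g$ be the average of all minimum half-cuts. Let $\dist_i(v)$ be the least $g$-weight of a path from $W_i$ to $v$, including $v$. For $\theta\in[0,1)$, the sets $R_i^\theta=\{v:\dist_i(v)\le\theta\}$ form a compatible family, since paths between different classes have $g$-weight at least $2$.

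Fix $v$ and put $e_i=\dist_i(v)-g(v)$. Then $v\in N(R_i^\theta)$ exactly when $e_i\le\theta<e_i+g(v)$. Also $e_i+e_j+g(v)\ge2$ for $i\ne j$. Choose $\theta$ uniformly at random. If at most one $e_i$ is below $1$, the expected cost at $v$ is at most $g(v)$. Otherwise, let $e_i,e_j$ be the two smallest values. The expected cost is then at most $(1-e_i)+(1-e_j)\le g(v)$. So the expected total cost is at most $\nu$.

Every family has cost at least $\nu$, and the family is constant for $\theta$ near $0$. Hence $(R_i^0)_i$ has cost exactly $\nu$. Every minimum half-cut vanishes on all the sets $R_i^0$. A vertex in $N(R_i^0)\cap N(R_j^0)$ with $i\ne j$ would therefore have value $2$ in every minimum half-cut, and would be forced. So the sets $N(R_i^0)$ are disjoint, and $\sum_i\lambda_i\le\sum_i|N(R_i^0)|=\nu$.
\end{proof}

The next lemma is the reduction to \chd{}.

\begin{lemma}\label{lem:encode}
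Suppose that each vertex lies in at most two of the sets $Z_i$. In linear time one can construct an instance $(\Phi,L,k)$ of \chd{} with the following properties.
\begin{enumerate}
\item[(a)] Any solution yields a multicut of size at most $k$.
\item[(b)] If there is a separating set $X$ with $N[C_i(X)]\subseteq Z_i$ for all $i$, then there is a solution.
\end{enumerate}
\end{lemma}

\begin{proof}
For every $i$ and $v\in Z_i$, create variables $\vin_{v,i}$ and $\vout_{v,i}$. The set $L$ contains $\vout_{w,i}$ for each $w\in W_i$, and $\neg\vout_{u,i}$ for each $u\in Z_i$ that has a neighbor outside $Z_i$. The clauses are as follows.
\begin{itemize}
\item For every ordered pair $u,v$ of adjacent vertices of $Z_i$, the hard clause $\vout_{u,i}\to\vin_{v,i}$.
\item For every request with both ends $u,v$ in $Z_i$, the hard clause $\neg\vout_{u,i}\vee\neg\vout_{v,i}$.
\item For $v\in Z_i\cap Z_j$ with $i\ne j$, the hard clause $\neg\vout_{v,i}\vee\neg\vin_{v,j}$.
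\item For $v\in Z_i$, the clause $\vin_{v,i}\to\vout_{v,i}$. It is hard if $v\in U$ and soft otherwise.
\end{itemize}
The at most two soft clauses of a vertex form a bundle. The third item supplies the coupling clauses.

(a) Let $Y$ be the set of vertices whose bundles are violated. By induction along paths, every $v\in C_i(Y)$ lies in $Z_i$ and has $\vout_{v,i}$ true. So no $C_i(Y)$ contains both ends of a request. A path in $G-Y$ joining the ends of a request would meet some class $W_i$, because the classes form a multicut. Both ends would then lie in $C_i(Y)$. Hence $Y$ is a multicut.

(b) Make $\vout_{v,i}$ true exactly when $v\in C_i(X)$, and $\vin_{v,i}$ true exactly when $v\in N[C_i(X)]$. The sets $C_i(X)$ are disjoint unions of components of $G-X$, so this assignment is feasible. A violated soft clause belongs to a vertex of some $N(C_i(X))\subseteq X$.
\end{proof}

\begin{lemma}\label{lem:labeled}
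There is an algorithm that, given a labeled instance, runs in time $k^{\bigoh(k)}(n+m+p)$ and returns a multicut of size at most $k$ or \No. If a separating set exists, it returns a multicut.
\end{lemma}

\begin{proof}
Return \No{} if $\nu>2k$; this includes the case $k<0$. To \emph{take} a vertex means to delete it, add it to the output, and decrease $k$ by one. If there is a forced vertex $v$, branch into taking $v$ and adding $v$ to $U$. Otherwise, $\sum_i\lambda_i=\nu\le2k$ by Lemma~\ref{lem:regions}, and we try all of the following.
\begin{enumerate}
\item For each $i$ and $v\in N(Z_i)$, take $v$ and recurse.
\item For each $i$ and $v\in N(Z_i)$, add $v$ to $W_i$ and to $U$, and recurse.
\item Apply Theorem~\ref{thm:chd} to the instance of Lemma~\ref{lem:encode}. The hypothesis of that lemma holds by Lemma~\ref{lem:regions}.
\end{enumerate}

The classes remain a multicut in every branch, so every output is a multicut of size at most $k$. Now let $X$ be separating. The branching on a forced vertex is exhaustive. If some $v\in N(Z_i)$ lies in $X$ or in $C_i(X)$, then option 1 or option 2 preserves a separating set. Otherwise $C_i(X)$ avoids $N(Z_i)$ for every $i$, and so $C_i(X)\subseteq Z_i$. Since $N(C_i(X))\subseteq X$ also avoids $N(Z_i)$, we have $N[C_i(X)]\subseteq Z_i$. Then option 3 succeeds.

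For the running time, use the measure $3k-\nu$, which is nonnegative unless we return \No{} at once. Taking a vertex lowers $\nu$ by at most $2$, so it decreases the measure. Adding a forced vertex to $U$ decreases the measure as well. Option 2 decreases neither $\nu$ nor any $\lambda_j$, and it increases $\lambda_i$ by \eqref{eq:furthest}. By Lemma~\ref{lem:regions}(b), either $\nu$ increases or the new instance has a forced vertex. So the measure never increases, and it decreases at least once in any two consecutive steps. The search tree has depth $\bigoh(k)$ and degree $\bigoh(k)$, and each node takes time $k^{\bigoh(k)}(n+m+p)$.
\end{proof}

\begin{lemma}\label{lem:compress}
Given $(G,\T,k)$ and a multicut $W$, one can find a multicut of size at most $k$, or decide that there is none, in time $(|W|+1)\,k^{\bigoh(k)}(n+m+p)$.
\end{lemma}

\begin{proof}
Suppose first that $|W|\le k+1$, and let $X$ be a multicut of size at most $k$. Try all $k^{\bigoh(k)}$ possibilities for $X\cap W$ and for the partition of $W\setminus X$ by the components of $G-X$. Take the vertices of $X\cap W$, use the parts as classes, and let $U$ be their union. For the correct choice $X\setminus W$ is separating, so Lemma~\ref{lem:labeled} finds a multicut.

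In general, start from $G-W$, for which the empty set is a multicut. Restore the vertices of $W$ and their requests one vertex at a time. At each step, the previous solution together with the restored vertex is a multicut of size at most $k+1$, and we apply the first case. If an intermediate instance has no solution, then neither does $(G,\T,k)$.
\end{proof}

\subsection{Linear time algorithm for \vmc}

It remains to find a multicut of size $k^{\bigoh(1)}$. We give two ways of shrinking an instance, one for the requests and one for the graph. Assume that $k\ge1$ and $p\ge1$; the other cases are trivial.

\begin{lemma}\label{lem:requests}
In time $k^{\bigoh(k)}(n+m+p)$ one can conclude that there is no multicut of size at most $k$, or find a set $S$ of $\bigoh(k^2)$ vertices such that at most $p/2$ requests have both ends in one component of $G-S$.
\end{lemma}

\begin{proof}
Let the weight of a vertex be the number of request ends at it. The total weight is $2p$. Put $\tau=p/(4k)$. For $j=0,\dots,k$ we construct a set $B_j$ in the graph $G_j=G-(B_0\cup\dots\cup B_{j-1})$.

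Consider only those components of $G_j$ that contain both ends of some request. A multicut meets each of them, so we may stop if there are more than $k$. Choose a rooted spanning tree in each, forming a forest $F$, and process the vertices bottom-up. Put a vertex into $B_j$ and detach its remaining subtree if it is a root or if that subtree has weight more than $\tau$. Then $|B_j|\le k+2p/\tau=9k$. Every component of $F-B_j$ has weight at most $\tau$ and hangs from a vertex of $B_j$.

For each $b\in B_j$, greedily pack the components hanging from $b$ into \emph{groups} of weight at most $2\tau$, so that all but at most one of these groups have weight at least $\tau$. There are at most $17k$ groups in round $j$. Each group, together with its vertex $b$, induces a connected subgraph. For every pair of groups of round $j$, possibly equal, that is joined by a request, choose one such request as a \emph{representative}.

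Let $\T_0$ be the set of representatives from all rounds, so $|\T_0|=\bigoh(k^3)$. The ends of these requests form a multicut for $\T_0$. By Lemma~\ref{lem:compress}, we find a multicut $Y$ for $\T_0$ in $G$ of size at most $k$, or conclude that there is none for $\T$. Let $S=Y\cup B_0\cup\dots\cup B_k$.

The $k+1$ sets $B_j$ are disjoint, so $Y\cap B_j=\emptyset$ for some $j$. Consider a request whose ends are connected in $G-S$. They lie in groups $\Gamma$ and $\Gamma'$ of round $j$. If $Y$ avoided both groups, then $\Gamma\cup\Gamma'$ would lie in one component of $G-Y$, and $Y$ would not separate the representative of this pair. So the request has an end in one of the at most $k$ groups of round $j$ that meet $Y$. These groups have total weight at most $2k\tau=p/2$.
\end{proof}

Put $d=8(k+1)$, $K=kd^2+1$ and $\varepsilon=1/(16(k+1)K)$.

\begin{lemma}\label{lem:graph}
Suppose that $m\le(k+1)n$ and $p<\varepsilon n$. In time $k^{\bigoh(1)}n$ one can construct $(G',\T')$ with at most $(1-\varepsilon)n$ vertices, $m$ edges and $p$ requests, such that:
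\begin{enumerate}
\item[(a)] if $(G,\T)$ has a multicut of size at most $k$, then so does $(G',\T')$;
\item[(b)] a multicut of $(G',\T')$ of size at most $k$ can be turned in linear time into a multicut of $(G,\T)$ of size at most $2k$.
\end{enumerate}
\end{lemma}

\begin{proof}
Find a maximal matching $M$. If $|M|\ge\varepsilon n$, contract its edges and map the requests accordingly. The image of a multicut is a multicut, because a path avoiding the image lifts to a path avoiding the original set. The preimage of a multicut is also a multicut, of at most twice the size.

Otherwise, $C=V(M)$ is a vertex cover of size less than $2\varepsilon n$. Let $I$ be the set of vertices outside $C$ that have degree at most $d$ and are not ends of requests. Fewer than $n/4$ vertices have degree above $d$, so $|I|\ge n-n/4-4\varepsilon n\ge 5n/8$.

Let $H$ be the graph on $C$ in which two vertices are adjacent if they have a common neighbor in $I$. We construct it, with the list of common neighbors for each edge, by radix sorting at most $d^2n$ pairs. Obtain $H_1$ from Proposition~\ref{prop:ni} with parameter $K$. For every edge of $H_1$, \emph{keep} $k+1$ common neighbors of its ends in $I$, or all of them if there are fewer. We keep at most $(k+1)K|C|<n/8$ vertices. Let $G'$ be obtained by deleting the vertices of $I$ that are not kept, and let $\T'=\T$. At least $n/2$ vertices are deleted, and (a) is immediate.

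For (b), let $Y$ be a multicut of $(G',\T)$ with $|Y|\le k$. We show that $Y$ is a multicut of $(G,\T)$. The deleted vertices are not ends of requests, and all their neighbors are in $C$. So it suffices to show that any two neighbors $c,c'\notin Y$ of a deleted vertex $v$ are connected in $G'-Y$.

If $cc'\in E(H_1)$, then $k+1$ common neighbors were kept for this edge, since $v$ was not kept. One of them avoids $Y$. Otherwise $c$ and $c'$ are joined by $K$ internally vertex-disjoint paths in $H_1$. A vertex of $Y\cap C$ lies on at most one of these paths. A vertex of $Y\cap I$ is a common neighbor for at most $d^2$ of their edges. As $K>kd^2$, one path is affected by no vertex of $Y$. Replacing each of its edges by a path through a kept common neighbor gives a walk from $c$ to $c'$ in $G'-Y$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Consider \vmc{} first. If there are no requests, return $\emptyset$. Otherwise replace $G$ by the subgraph given by Proposition~\ref{prop:ni} with parameter $k+1$. This does not change the components of $G-X$ for any $X$ with $|X|\le k$, and now $m\le(k+1)n$.

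If $p\ge\varepsilon n$, apply Lemma~\ref{lem:requests}, and recurse on $G$ with the requests that $S$ does not separate. If $p<\varepsilon n$, recurse on the instance given by Lemma~\ref{lem:graph}. In both cases the parameter is still $k$, and a negative answer is correct for the current instance. From a positive answer we get a multicut of the current instance of size $\bigoh(k^2)$, by adding $S$ in the first case and by Lemma~\ref{lem:graph}(b) in the second. We then finish with Lemma~\ref{lem:compress}.

Let $N=n+p$. In the first case $N\le2p/\varepsilon$, and $N$ decreases by at least $p/2$. In the second case $N\le2n$, and $N$ decreases by at least $\varepsilon n$. So there is one recursive call, in which $N$ is smaller by a factor of at least $1-\varepsilon/4$. After the first sparsification, the work outside this call is $k^{\bigoh(k)}N$. Since $1/\varepsilon=\bigoh(k^4)$, the geometric sum gives total time $\bigoh(m)+k^{\bigoh(k)}(n+p)$.

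For \emc{}, subdivide each edge. Replace each original vertex by $k+1$ twins, and each request by all requests between twins of its ends. An edge multicut gives a vertex multicut consisting of subdivision vertices. Conversely, a vertex multicut of size at most $k$ misses a twin of every original vertex, so its subdivision vertices give an edge multicut. The size of the instance grows by a factor of $\bigoh(k^2)$.
\end{proof}

\subsection{Clustering and coupled cuts}

In \textsc{Fuzzy Cluster Editing}, each edge of a graph is marked $+$ or $-$. We seek a partition of the vertices with at most $k$ errors, where an error is a $+$ edge between two parts or a $-$ edge inside a part.

\textsc{Coupled MinCut} asks for a Boolean assignment that violates at most $k$ constraints. Each constraint is $(a=0)$, $(a=1)$, or
\[
R(a,b,c,e)\ \equiv\ (a=b)\wedge(c=e)\wedge(\bar a\vee\bar c).
\]

\begin{corollary}
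\textsc{Fuzzy Cluster Editing} and \textsc{Coupled MinCut} can be solved deterministically in time $k^{\bigoh(k)}$ times the input size.
\end{corollary}

\begin{proof}
For the first problem we use the reduction of~\cite{DEFI06}. Replace each $-$ edge $uv$ by a new vertex $u'$, an edge $uu'$ and a request $\{u',v\}$. Then solve \emc{}.

For the second, add two variables that $L$ fixes to true and to false. Each unary constraint becomes a single soft clause involving one of them. For each constraint $R(a,b,c,e)$, create new variables $x,y,x',y'$ and the bundle $\{x\to y,\ x'\to y'\}$ with its coupling clauses. For $u\in\{a,b\}$ add the hard clauses $y\to u$ and $u\to x$. For $u\in\{c,e\}$ add the hard clauses $y'\to u$ and $u\to x'$.

If the hard clauses and the bundle are satisfied, then $R$ holds. Conversely, if $R$ holds, setting $x=y=a$ and $x'=y'=c$ satisfies all these clauses. If $R$ fails, setting $x=x'=1$ and $y=y'=0$ violates only the bundle. Now apply Theorem~\ref{thm:chd}.
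\end{proof}

\section{Conclusions}

We have shown that \vmc{} and \emc{} have deterministic FPT algorithms with a linear dependence on the input size. The central step is to add one merging rule to the branching on skew-symmetric minimum cuts. We have not tried to optimize the constant in the exponent.

Two questions remain. First, we do not obtain a $2^{\bigoh(k)}$ dependence for \vmc{}. In Section~\ref{sec:algo}, the only obstacle is the choice of two lists for each merge, and it would be interesting to know whether these choices can be made with $\bigoh(k)$ bits in total. Second, step 3 of that algorithm accepts any assignment with few violated clauses, and so it does not handle weights. We leave open whether the weighted problem, which is FPT~\cite{KMPSW24}, also has a deterministic linear time FPT algorithm.

\begin{thebibliography}{99}\small
\bibitem{ALLS26} A. Anand, E. Lee, Y. Long and T. Saranurak. Local important separators with applications to unbreakable decomposition and multicut. arXiv:2610.39030, 2026.
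\bibitem{APT79} B. Aspvall, M. F. Plass and R. E. Tarjan. A linear-time algorithm for testing the truth of certain quantified Boolean formulas. \emph{Inf. Process. Lett.} 8, 1979.
\bibitem{Bod96} H. L. Bodlaender. A linear-time algorithm for finding tree-decompositions of small treewidth. \emph{SIAM J. Comput.} 25, 1996.
\bibitem{BDT18} N. Bousquet, J. Daligault and S. Thomass\'e. Multicut is FPT. \emph{SIAM J. Comput.} 47, 2018.
\bibitem{Chu26} H. Chu, Y. Liu, D. Lokshtanov, J. Peng, K. Tian and M. Xiao. Faster parameterized vertex multicut. arXiv:2602.13981, 2026.
\bibitem{CPPW13} M. Cygan, M. Pilipczuk, M. Pilipczuk and J. O. Wojtaszczyk. On multiway cut parameterized above lower bounds. \emph{ACM Trans. Comput. Theory} 5, 2013.
\bibitem{DEFI06} E. D. Demaine, D. Emanuel, A. Fiat and N. Immorlica. Correlation clustering in general weighted graphs. \emph{Theoret. Comput. Sci.} 361, 2006.
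\bibitem{FM06} U. Feige and M. Mahdian. Finding small balanced separators. \emph{STOC}, 2006.
\bibitem{GVY04} N. Garg, V. V. Vazirani and M. Yannakakis. Multiway cuts in node weighted graphs. \emph{J. Algorithms} 50, 2004.
\bibitem{IOY14} Y. Iwata, K. Oka and Y. Yoshida. Linear-time FPT algorithms via network flow. \emph{SODA}, 2014.
\bibitem{IYY18} Y. Iwata, Y. Yamaguchi and Y. Yoshida. 0/1/all CSPs, half-integral $A$-path packing, and linear-time FPT algorithms. \emph{FOCS}, 2018.
\bibitem{KKPW21} E. J. Kim, S. Kratsch, M. Pilipczuk and M. Wahlstr\"om. Solving hard cut problems via flow-augmentation. \emph{SODA}, 2021.
\bibitem{KKPW23} E. J. Kim, S. Kratsch, M. Pilipczuk and M. Wahlstr\"om. Flow-augmentation III: complexity dichotomy for Boolean CSPs parameterized by the number of unsatisfied constraints. \emph{SODA}, 2023.
\bibitem{KMPSW24} E. J. Kim, T. Masa\v{r}\'{\i}k, M. Pilipczuk, R. Sharma and M. Wahlstr\"om. On weighted graph separation problems and flow augmentation. \emph{SIAM J. Discrete Math.} 38, 2024.
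\bibitem{Kor25} T. Korhonen. Linear-time algorithms for $k$-edge-connected components, $k$-lean tree decompositions, and more. \emph{STOC}, 2025.
\bibitem{LRS18} D. Lokshtanov, M. S. Ramanujan and S. Saurabh. When recursion is better than iteration: a linear-time algorithm for acyclicity with few error vertices. \emph{SODA}, 2018.
\bibitem{Marx06} D. Marx. Parameterized graph separation problems. \emph{Theoret. Comput. Sci.} 351, 2006.
\bibitem{MR14} D. Marx and I. Razgon. Fixed-parameter tractability of multicut parameterized by the size of the cutset. \emph{SIAM J. Comput.} 43, 2014.
\bibitem{NI92} H. Nagamochi and T. Ibaraki. A linear-time algorithm for finding a sparse $k$-connected spanning subgraph of a $k$-connected graph. \emph{Algorithmica} 7, 1992.
\bibitem{RS13} M. S. Ramanujan and S. Saurabh. Linear time parameterized algorithms via skew-symmetric multicuts. arXiv:1304.7505, 2013.
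\end{thebibliography}

\end{document}
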